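# The quantum capacity of the low-noise depolarizing channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the quantum capacity of the qubit depolarizing channel for every error probability $p\le 4\%$. It equals the hashing bound. More generally, in every dimension, coherent information is additive on a whole neighbourhood of the identity channel. We also prove that hashing is optimal for the depolarizing channel exactly on an interval $[0,p_c]$, with $0.04\le p_c<0.155$. It follows that quantum LDPC codes approach the true capacity at low noise, and that the private capacity there strictly exceeds the quantum capacity.

## 1. Introduction

Tillich and Zémor [1] constructed quantum LDPC codes of positive rate and distance $\sqrt n$. Linear distance has since been achieved [2], and quantum LDPC codes are now known to approach the rate of random stabilizer codes on every Pauli channel [3]. The information-theoretic question that motivated [1] has remained open. Its introduction recalls that the capacity of the depolarizing channel is unknown, and argues that capacity "can only be achieved by making use of degeneracy". We find this capacity at low noise. We also show that degeneracy raises the achievable rate precisely above a critical noise level.

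All spaces are finite-dimensional and logarithms are binary. A channel $\mathcal N$ from $A$ to $B$ has an isometric dilation $V:A\to B\otimes E$ and a complement $\mathcal N^c(X)=\operatorname{Tr}_B VXV^\dagger$. Put
$$I_c(\rho,\mathcal N)=S(\mathcal N(\rho))-S(\mathcal N^c(\rho)),\qquad Q^{(1)}(\mathcal N)=\max_\rho I_c(\rho,\mathcal N).$$
By the Lloyd–Shor–Devetak theorem [4], the quantum capacity is
$$Q(\mathcal N)=\sup_n \tfrac1n\,Q^{(1)}(\mathcal N^{\otimes n}).$$

Let $\sigma_0=I,\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. The depolarizing channel and the entropy of its error are
$$\mathcal D_p(\rho)=(1-p)\rho+\frac p3\sum_{a=1}^3\sigma_a\rho\sigma_a,\qquad H(p)=-(1-p)\log(1-p)-p\log\frac p3 .$$

### Previous results

*Lower bounds.* Bennett, DiVincenzo, Smolin and Wootters [5] proved the hashing bound $Q(\mathcal D_p)\ge 1-H(p)$, which vanishes at $p\approx0.1893$. Degenerate codes beat it near that point [6, 7]. The latest constructions give positive capacity up to $p\approx0.2029$ [8].

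*Upper bounds.* No-cloning gives $Q(\mathcal D_p)=0$ for $1/4\le p\le 3/4$ [9]. For smaller $p$, the best bounds use degradable extensions and approximate degradability [10]. Leditzky, Leung and Smith [11] proved
$$Q(\mathcal D_p)=1-H(p)+O\big(p^2\log(1/p)\big).$$
They also proved $Q=Q^{(1)}+O(\varepsilon^{3/2}\log(1/\varepsilon))$ for channels $\varepsilon$-close to the identity.

*Exact values.* One has $Q=Q^{(1)}$ for degradable channels [12], and for Watanabe's less noisy and more capable channels [13]. All of these have complements of zero quantum capacity, whereas $\mathcal D_p^c$ has positive capacity at arbitrarily small $p>0$ [14]. To my knowledge, $Q(\mathcal D_p)$ was not known for any $p\in(0,1/4)$.

### New results

**Theorem 1.** *For $0\le p\le 0.04$ and every $n$, we have $Q^{(1)}(\mathcal D_p^{\otimes n})=n(1-H(p))$. Hence*
$$Q(\mathcal D_p)=1+(1-p)\log(1-p)+p\log(p/3).$$
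*The hashing bound is also the capacity of every qubit Pauli channel with total error probability at most $0.016$. The same holds for the BB84 channel (independent bit and phase flips, each of probability $q$) for $q\le0.015$.*

**Theorem 2.** *For every $d$ there is $\varepsilon_d>0$ with the following property. Let $\mathcal N_1,\dots,\mathcal N_n$ be channels with input dimension $d$. Suppose there are channels $\mathcal R_i$ with $\|\mathcal R_i\circ\mathcal N_i-\mathrm{id}\|_\diamond\le\varepsilon_d$. Then*
$$Q^{(1)}(\mathcal N_1\otimes\dots\otimes\mathcal N_n)=\sum_i Q^{(1)}(\mathcal N_i).$$
*In particular, $Q=Q^{(1)}$ on a neighbourhood of the identity channel.*

**Theorem 3.** *There is $p_c\in[0.04,\,0.155)$ such that $Q(\mathcal D_p)=1-H(p)$ for $p\le p_c$, and $Q(\mathcal D_p)>1-H(p)$ for $p_c<p\le3/4$.*

The capacity is therefore not analytic at $p_c$. At $p=0.155$ the hashing rate is about $0.13$, so hashing is already suboptimal well before its rate vanishes.

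### Method

As in [13], we compare relative entropies at the receiver and at the environment. We only need the comparison against one fixed product state. We deduce it from an inequality between quadratic forms, required to hold for *all* positive operators on $B\otimes E$, including those that no input produces. This extra generality lets us truncate the receiver's state to its typical subspace and then pull the result back to the input with $V^\dagger$.

The quadratic inequality tensorizes because it passes through measurements. That step conditions on classical outcomes, as in the additivity proofs for entanglement-breaking channels [15].

## 2. Preliminaries

We use standard facts freely: data processing, strong subadditivity, Fannes' inequality, the gentle measurement lemma and the method of types.

Let $\tau$ be a full-rank state, $M=(M_y)$ a finite POVM, and $X$ a Hermitian operator. Define
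$$\|X\|_\tau^2=\operatorname{Tr}\big(X\tau^{-1/2}X\tau^{-1/2}\big)=\|\tau^{-1/4}X\tau^{-1/4}\|_2^2,\qquad \|X\|_{M,\tau}^2=\sum_y\frac{(\operatorname{Tr}XM_y)^2}{\operatorname{Tr}\tau M_y}.$$
Zero POVM elements are omitted from the sum.

For a state $\xi$, the quantity $\log\|\xi\|_\tau^2$ is the sandwiched Rényi divergence of order 2. Its monotonicity in the order and its data processing inequality [16] give
$$D(\xi\|\tau)\le\log\|\xi\|_\tau^2,\qquad\qquad \|X\|_{M,\tau}\le\|X\|_\tau\quad(X\ge0).\tag{1}$$

A *pair* $(\mathcal N,\alpha)$ consists of a channel and a full-rank input state. For a pair we always write
$$\zeta=\mathcal N(\alpha),\qquad\tau=\mathcal N^c(\alpha).$$
The range of $V$ lies in $\operatorname{supp}\zeta\otimes\operatorname{supp}\tau$. We shrink $B$ and $E$ so that $\zeta$ and $\tau$ have full rank. For an input $\rho$, we write $\rho_B$ and $\rho_E$ for the two outputs.

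Call the pair *stationary* if $(\mathcal N^c)^\dagger(\log\tau)-\mathcal N^\dagger(\log\zeta)$ is a multiple of the identity. Taking the trace against $\alpha$ shows that the multiple is $I_c(\alpha,\mathcal N)$. This operator is the gradient of $I_c(\cdot,\mathcal N)$ at $\alpha$ in traceless directions. Thus every full-rank maximizer of $I_c$ is stationary.

Let $(\mathcal N_i,\alpha_i)$ be stationary pairs and let $\rho$ be any joint input. Expanding the relative entropies gives
$$I_c\Big(\rho,\bigotimes_i\mathcal N_i\Big)-\sum_i I_c(\alpha_i,\mathcal N_i)=D\Big(\rho_E\,\Big\|\bigotimes_i\tau_i\Big)-D\Big(\rho_B\,\Big\|\bigotimes_i\zeta_i\Big).\tag{2}$$

## 3. A single-letter criterion for additivity

**Definition.** A pair $(\mathcal N,\alpha)$ is *admissible* if there are POVMs $M$ on $A$ and $L$ on $B$ such that:

- **(a)** $\|\mathcal N^c(X)\|_\tau\le\|X\|_{M,\alpha}$ for every Hermitian $X$ on $A$;
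- **(b)** $\|V^\dagger\omega V\|_{M,\alpha}\le\|\operatorname{Tr}_E\omega\|_{L,\zeta}$ for every $\omega\ge0$ on $B\otimes E$.

**Lemma 4.** *If $(\mathcal N,\alpha)$ and $(\mathcal N',\alpha')$ are admissible, so is $(\mathcal N\otimes\mathcal N',\alpha\otimes\alpha')$.*

*Proof.* Use the product POVMs $M\otimes M'$ and $L\otimes L'$.

(a) The squares of the two sides of (a) are positive semidefinite quadratic forms on the real space of Hermitian operators. Their Gram matrices satisfy $0\le G_1\le G_2$, and likewise $0\le G_1'\le G_2'$ for the second pair. The Hermitian operators on $A\otimes A'$ form the real tensor product of the two spaces. On it, the forms of the product pair have Gram matrices $G_1\otimes G_1'$ and $G_2\otimes G_2'$, and
$$G_1\otimes G_1'\le G_2\otimes G_1'\le G_2\otimes G_2'.$$

(b) Put $K_y=VM_yV^\dagger\ge0$ and $J_z=L_z\otimes I_E\ge0$. Put $\mu_y=\operatorname{Tr}\alpha M_y$ and $\nu_z=\operatorname{Tr}\zeta L_z$. Condition (b) says that
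$$\sum_y\frac{(\operatorname{Tr}\omega K_y)^2}{\mu_y}\le\sum_z\frac{(\operatorname{Tr}\omega J_z)^2}{\nu_z}\qquad(\omega\ge0).$$
Now let $\omega\ge0$ act on $BEB'E'$. Then
$$\sum_{y,y'}\frac{\big(\operatorname{Tr}\omega(K_y\otimes K'_{y'})\big)^2}{\mu_y\mu'_{y'}}
\le\sum_{z,y'}\frac{\big(\operatorname{Tr}\omega(J_z\otimes K'_{y'})\big)^2}{\nu_z\mu'_{y'}}
\le\sum_{z,z'}\frac{\big(\operatorname{Tr}\omega(J_z\otimes J'_{z'})\big)^2}{\nu_z\nu'_{z'}}.$$
The first step applies (b), for each $y'$, to the positive operator $\operatorname{Tr}_{B'E'}[\omega(I\otimes K'_{y'})]$. The second applies (b) of the primed pair, for each $z$, to the positive operator $\operatorname{Tr}_{BE}[\omega(J_z\otimes I)]$. ∎

**Lemma 5.** *If $(\mathcal N,\alpha)$ is admissible, then $D(\rho_E\|\tau)\le D(\rho_B\|\zeta)$ for every input state $\rho$.*

*Proof.* Write $V_k=V^{\otimes k}$. By Lemma 4, conditions (a) and (b) hold for $k$ copies. Together with (1), they give, for every $\omega\ge0$ on $B^kE^k$,
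$$\big\|(\mathcal N^c)^{\otimes k}(V_k^\dagger\omega V_k)\big\|_{\tau^{\otimes k}}\le\|\operatorname{Tr}_{E^k}\omega\|_{\zeta^{\otimes k}}.\tag{3}$$

*Truncation at the receiver.* Fix $\delta>0$ and put $h=-\operatorname{Tr}\rho_B\log\zeta$. Define two projectors on $B^k$:

- $\Pi_1$ is the spectral projector of $\rho_B^{\otimes k}$ for the eigenvalues at most $2^{-k(S(\rho_B)-\delta)}$;
- $\Pi_2$ is the spectral projector of $\zeta^{\otimes k}$ for the eigenvalues at least $2^{-k(h+\delta)}$.

By the law of large numbers, $\operatorname{Tr}\rho_B^{\otimes k}\Pi_i\to1$ for $i=1,2$. Let $T=\Pi_2\Pi_1\otimes I_{E^k}$ and
$$\omega=TV_k\,\rho^{\otimes k}\,V_k^\dagger T^\dagger.$$
Its marginal on $B^k$ is $\Pi_2\Pi_1\rho_B^{\otimes k}\Pi_1\Pi_2$. Since $\|(\zeta^{\otimes k})^{-1/4}\Pi_2\|_\infty\le2^{k(h+\delta)/4}$, we get
$$\|\operatorname{Tr}_{E^k}\omega\|^2_{\zeta^{\otimes k}}\le2^{k(h+\delta)}\,\|\Pi_1\rho_B^{\otimes k}\Pi_1\|_2^2\le2^{k(D(\rho_B\|\zeta)+2\delta)}.\tag{4}$$

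*Pulling back.* Let $\psi$ purify $\rho^{\otimes k}$. Then $\psi'=V_k^\dagger TV_k\psi$ purifies $V_k^\dagger\omega V_k$, and
$$\|\psi'-\psi\|\le\|(I-T)V_k\psi\|\le\|(I-\Pi_2)V_k\psi\|+\|(I-\Pi_1)V_k\psi\|\to0.$$
Hence $\xi_k=(\mathcal N^c)^{\otimes k}(V_k^\dagger\omega V_k)$ satisfies $\|\xi_k-\rho_E^{\otimes k}\|_1\to0$. The same holds for the state $\hat\xi_k=\xi_k/\operatorname{Tr}\xi_k$.

Both $\log\dim E^k$ and $\|\log\tau^{\otimes k}\|_\infty$ are $O(k)$. Fannes' inequality therefore gives
$$D(\hat\xi_k\|\tau^{\otimes k})=kD(\rho_E\|\tau)+o(k).$$
On the other hand, (1), (3) and (4) give
$$D(\hat\xi_k\|\tau^{\otimes k})\le k\big(D(\rho_B\|\zeta)+2\delta\big)+o(1).$$
Divide by $k$, let $k\to\infty$, and then let $\delta\to0$. ∎

**Theorem 6.** *If the pairs $(\mathcal N_i,\alpha_i)$ are stationary and admissible, then*
$$Q^{(1)}\Big(\bigotimes_i\mathcal N_i\Big)=\sum_iI_c(\alpha_i,\mathcal N_i).$$

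*Proof.* The product pair is admissible by Lemma 4. By Lemma 5, the right side of (2) is at most zero for every $\rho$. It equals zero for $\rho=\bigotimes_i\alpha_i$. ∎

## 4. Pauli channels: proof of Theorem 1

Let $\mathcal N(\rho)=\sum_{a=0}^3p_a\sigma_a\rho\sigma_a$. For $\{a,b,c\}=\{1,2,3\}$, put
$$\eta_a=1-2(p_b+p_c),\qquad\beta_a=2\sqrt{p_0p_a}+2\sqrt{p_bp_c}.$$
Thus $\mathcal N^\dagger(\sigma_a)=\eta_a\sigma_a$.

**Proposition 7.** *Suppose that $\eta_a\ge\eta>0$ and $\beta_a\le\beta$ for $a=1,2,3$, and that*
$$\beta\,(3+2\gamma^2)\le\eta^2,\qquad\text{where }\ \gamma=\sqrt{1-\eta^2}+\sqrt{\beta/8}.\tag{5}$$
*Then $(\mathcal N,I/2)$ is stationary and admissible.*

*Proof.* Take $V=\sum_a\sqrt{p_a}\,\sigma_a\otimes|a\rangle$, omitting terms with $p_a=0$. Then $\zeta=I/2$ and $\tau=\operatorname{diag}(p_a)$. Also $(\mathcal N^c)^\dagger(\log\tau)=(\sum_a p_a\log p_a)I$, so the pair is stationary.

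By (5), $3\beta\le1$. So the following are POVMs, each with six outcomes:
$$M_{a,\pm}=\tfrac16\big(I\pm\sqrt{3\beta}\,\sigma_a\big),\qquad L_{a,\pm}=\tfrac16(I\pm\sigma_a).$$
For $X=\frac12(tI+r\cdot\sigma)$ with $t\in\mathbb R$ and $r\in\mathbb R^3$, we have
$$\|X\|^2_{M,I/2}=t^2+\beta|r|^2,\qquad\|X\|^2_{L,I/2}=t^2+\tfrac13|r|^2.$$

*Condition (a).* The $(i,j)$ entry of $\tau^{-1/4}\mathcal N^c(X)\tau^{-1/4}$ is $(p_ip_j)^{1/4}\operatorname{Tr}(X\sigma_j\sigma_i)$. Summing squared moduli gives
$$\|\mathcal N^c(X)\|_\tau^2=t^2+\sum_a\beta_ar_a^2\le t^2+\beta|r|^2.$$

*Condition (b).* By homogeneity, assume $\operatorname{Tr}\omega=1$. Write
$$V^\dagger\omega V=\tfrac12(tI+r\cdot\sigma),\qquad\operatorname{Tr}_E\omega=\tfrac12(I+s\cdot\sigma).$$
Let $P=VV^\dagger$, $P^\perp=I-P$ and $u=\operatorname{Tr}\omega P^\perp=1-t$. We must show $t^2+\beta|r|^2\le1+\frac13|s|^2$. Since $1-t^2\ge2tu$, it suffices to prove
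$$\beta|r|^2\le\tfrac13|s|^2+2tu.\tag{6}$$
Positivity gives $|r|\le t$, so (6) holds if $u\ge\beta t/2$. It also holds if $r=0$. Assume from now on that $u<\beta t/2$ and $r\ne0$.

Define $v_a=\lambda r_a/(\eta_a|r|)$, with $\lambda>0$ chosen so that $|v|=1$. Then $\lambda\ge\eta$. The observable $O=(v\cdot\sigma)\otimes I_E$ satisfies $O^2=I$ and $V^\dagger OV=\lambda\,(r\cdot\sigma)/|r|$. Consequently
$$\operatorname{Tr}\omega POP=\lambda|r|,\qquad(P^\perp OP)^\dagger(P^\perp OP)=P-(POP)^2=(1-\lambda^2)P.$$
By Cauchy–Schwarz,
$$|\operatorname{Tr}\omega P^\perp OP|\le\|\omega^{1/2}P^\perp\|_2\,\|P^\perp OP\,\omega^{1/2}\|_2=\sqrt{(1-\lambda^2)\,tu}.$$
Also $|\operatorname{Tr}\omega P^\perp OP^\perp|\le u$ and $|\operatorname{Tr}\omega O|\le|s|$. Splitting $O$ into its four blocks yields
$$\eta|r|\le|s|+2\sqrt{1-\eta^2}\,\sqrt{tu}+u\le|s|+2\gamma\sqrt{tu}.$$
The last step uses $u\le\sqrt{\beta tu/2}$. A second application of Cauchy–Schwarz gives
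$$\eta^2|r|^2\le(3+2\gamma^2)\big(\tfrac13|s|^2+2tu\big).$$
With (5), this proves (6). ∎

*Proof of Theorem 1.* The value $I_c(I/2,\mathcal N)=1+\sum_ap_a\log p_a$ is the hashing bound. By Theorem 6, it remains to check the hypotheses of Proposition 7.

The values $(\beta,\eta)=(0.253,\,0.946)$ satisfy (5): the left side is below $0.887$ and the right side is above $0.894$. They cover two cases.

- For $\mathcal D_p$ with $p\le0.04$, we have $\eta_a=1-4p/3>0.946$ and $\beta_a=2\sqrt{p(1-p)/3}+2p/3<0.25295$.
- If $1-p_0\le0.016$, then $\eta_a\ge0.968$ and
$$\beta_a\le2\sqrt{(p_0+p_b)(p_a+p_c)}\le2\sqrt{0.984\cdot0.016}<0.251.$$

For the BB84 channel with $q\le0.015$, we have $\eta_a\ge(1-2q)^2>0.94$ and $\beta_a\le2\sqrt{q(1-q)}<0.244$. At $(\beta,\eta)=(0.244,\,0.94)$, the left side of (5) is below $0.863$ and the right side is $0.8836$. ∎

## 5. All low-noise channels: proof of Theorem 2

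Let $\|\mathcal R\circ\mathcal N-\mathrm{id}\|_\diamond\le\varepsilon\le\frac12$, and let $\alpha$ maximize $I_c(\cdot,\mathcal N)$. By Theorem 6, it suffices to show that $(\mathcal N,\alpha)$ is stationary and admissible once $\varepsilon$ is small in terms of $d$ alone.

**Step 1: the maximizer has full rank.** We have
$$S(\alpha)\ge I_c(\alpha,\mathcal N)\ge I_c(I/d,\mathcal N)\ge I_c(I/d,\mathcal R\circ\mathcal N).$$
The last term tends to $\log d$ as $\varepsilon\to0$, uniformly in $\mathcal N$ and $\mathcal R$. So for small $\varepsilon$ we have $\alpha\ge I/(2d)$, and the pair is stationary.

**Step 2: the environment learns little.** Composing $V$ with a dilation of $\mathcal R$ gives an isometry $W:A\to A\otimes E'\otimes E$. Let $\Phi$ be a maximally entangled unit vector on two copies of $A$, and put
$$g=(\langle\Phi|\otimes I)(I\otimes W)\Phi\in E'\otimes E.$$
Then $1-\varepsilon\le\|g\|^2\le1$. The map $W_0:\varphi\mapsto\varphi\otimes g$ satisfies $\|W-W_0\|_2^2=d(1-\|g\|^2)\le d\varepsilon$.

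Let $X_0$ be traceless and Hermitian. Then $\operatorname{Tr}_AW_0X_0W_0^\dagger=0$, so
$$\|\mathcal N^c(X_0)\|_1\le2\sqrt{d\varepsilon}\,\|X_0\|_1.$$
Moreover $\pm X_0\le2d\|X_0\|_1\,\alpha$, which gives $\|\tau^{-1/2}\mathcal N^c(X_0)\tau^{-1/2}\|_\infty\le2d\|X_0\|_1$. By Hölder's inequality,
$$\|\mathcal N^c(X_0)\|_\tau^2\le4d\sqrt{d\varepsilon}\,\|X_0\|_1^2.\tag{7}$$

**Step 3: condition (a).** Fix an informationally complete POVM $G$ on $\mathbb C^d$. There is $c\in(0,1]$, depending only on $G$, such that $\sum_y|\operatorname{Tr}XG_y|\ge c\|X\|_1$ for all Hermitian $X$. Cauchy–Schwarz and $\alpha\ge I/(2d)$ give
$$c^2\|X\|_1^2\le\|X\|_{G,\alpha}^2\le2d^2\|X\|_1^2.\tag{8}$$
Set
$$\kappa=\frac{c}{\sqrt{80}\,d},\qquad M_y=(1-\kappa)(\operatorname{Tr}\alpha G_y)\,I+\kappa G_y,\qquad L_y=\mathcal R^\dagger(G_y).$$
For $X=t\alpha+X_0$ with $X_0$ traceless, the cross terms vanish and
$$\|X\|_{M,\alpha}^2=t^2+\kappa^2\|X_0\|_{G,\alpha}^2,\qquad\|\mathcal N^c(X)\|_\tau^2=t^2+\|\mathcal N^c(X_0)\|_\tau^2.$$
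By (7) and (8), condition (a) holds as soon as $4d\sqrt{d\varepsilon}\le\kappa^2c^2$.

**Step 4: condition (b).** Let $\omega$ be a state on $BE$ with marginal $\omega_B$. Write $X=V^\dagger\omega V=t\alpha+X_0$ with $X_0$ traceless, and put $u=1-t$. Let
$$\ell=\sum_y|\operatorname{Tr}(\omega_B-\zeta)L_y|.$$
By Cauchy–Schwarz, $\|\omega_B\|_{L,\zeta}^2=1+\|\omega_B-\zeta\|^2_{L,\zeta}\ge1+\ell^2$.

With $P=VV^\dagger$ we have $\mathcal N(X)=\operatorname{Tr}_EP\omega P$. The gentle measurement lemma gives $\|\mathcal N(X)-\omega_B\|_1\le2\sqrt u$. Now
$$\mathcal N(X_0)=(\omega_B-\zeta)+(\mathcal N(X)-\omega_B)+u\zeta.$$
Since $\|\mathcal R(\mathcal N(X_0))\|_1\ge\frac12\|X_0\|_1$, it follows that
$$\tfrac c2\|X_0\|_1\le\sum_y|\operatorname{Tr}\mathcal N(X_0)L_y|\le\ell+3\sqrt u\le\sqrt{10(\ell^2+u)}.$$
By (8) and the choice of $\kappa$, we get $\kappa^2\|X_0\|^2_{G,\alpha}\le\ell^2+u$. Hence
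$$\|X\|^2_{M,\alpha}\le t^2+u+\ell^2\le1+\ell^2\le\|\omega_B\|^2_{L,\zeta}.$$
This is condition (b). ∎

## 6. Where hashing fails: proof of Theorem 3

For an $n$-qubit input $\rho$ to $\mathcal D_p^{\otimes n}$, write
$$D_E=D(\rho_E\|\tau^{\otimes n}),\qquad D_B=D(\rho_B\|I/2^n).$$
By (2), the gap above hashing is
$$\Gamma(p):=Q(\mathcal D_p)-(1-H(p))=\sup_{n,\rho}\frac{D_E-D_B}n\ \ge0.$$
Label Pauli strings additively by $e\in(\mathbb F_2^2)^n$. Let $\pi(\cdot)$ denote the i.i.d. error law on any number of qubits. Thus $\tau^{\otimes n}=\operatorname{diag}(\pi(e))$.

### 6.1 The gap is nondecreasing on $[0,3/4]$

Fix $\rho$ and a purification $\psi$ with reference system $R$. The diagonal of $\rho_E$ is $\pi$, so
$$D_E=nH(p)-S(BR)=S(e\,|\,BR).$$
The conditional entropy refers to the classical-quantum state $\sum_e\pi(e)|e\rangle\langle e|\otimes\sigma_e|\psi\rangle\langle\psi|\sigma_e$.

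An error of rate $p'\in[p,3/4]$ can be written as $e+e'$, where $e$ has rate $p$ and $e'$ is an independent depolarizing error. Conditioning on $e'$ cannot increase the entropy of $e+e'$ given $BR$, and it returns us to the problem at rate $p$. So $D_E$ is nondecreasing in $p$. By data processing, $D_B$ is nonincreasing.

Hence $\Gamma$ is nondecreasing. It is also a supremum of continuous functions, so its zero set is a closed interval $[0,p_c]$. Theorem 1 gives $p_c\ge0.04$. It remains to show that $\Gamma(0.155)>0$.

### 6.2 An input that beats hashing at $p=0.155$

Here $p_0=507/600$, $p_1=p_2=p_3=31/600$ and $\eta=p_0-p_1=119/150$.

Let $w$ be a large multiple of $600$, and put $m=23w$. The input consists of an *index register* of $m$ qubits and one *block* of $w$ qubits for each $j\in\mathbb F_2^m$. So $n=m+2^mw$.

Let $Z_j$ be the product of $\sigma_3$ over block $j$, and let $z_j$ be its label. Let $\Phi$ be maximally entangled between all the blocks and a reference $R$. Define
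$$\psi=2^{-m/2}\sum_j|j\rangle\otimes Z_j\Phi,\qquad\rho=\operatorname{Tr}_R|\psi\rangle\langle\psi|=2^{-n}\sum_{j,j'}|j\rangle\langle j'|\otimes Z_jZ_{j'}.$$
Equivalently, the blocks hold uniformly random bits, and the index register holds a pure state whose signs are the block parities. This is a phase state of the kind used in quantum fingerprinting [17]. In particular, $D(\rho\|I/2^n)=m$.

**The receiver.** Noise on the blocks multiplies each term with $j\ne j'$ by $\eta^{2w}$. It thus maps $\rho$ to $\eta^{2w}\rho+(1-\eta^{2w})I/2^n$. Convexity, followed by data processing for the noise on the index register, gives
$$D_B\le m\,\eta^{2w}\le23w\cdot2^{-0.66w}.\tag{9}$$

**The environment.** Write an error as $e=(f,g)$, with $f$ on the index register and $g$ on the blocks. Let $x(f)\in\mathbb F_2^m$ be the bit-flip part of $f$.

The vectors $|v\rangle=|b\rangle\otimes\sigma_h\Phi$, indexed by $v=(b,h)$, form an orthonormal basis of $BR$. Therefore
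$$\rho_E=\sum_v|\phi_v\rangle\langle\phi_v|,\qquad\phi_v(e)=\sqrt{\pi(e)}\,\langle v|\sigma_e|\psi\rangle.$$
The numbers $|\phi_v(e)|^2$ are the joint law of $(e,v)$ in the following experiment. Draw $e\sim\pi$ and an independent uniform $j$, and set $v=(j+x(f),\,g+z_j)$. Note that $(e,v)$ determines $j$.

Call $(e,v)$ *good* if it has positive probability and both of the following hold:

- $f$ has weight exactly $0.23m$;
- the restriction of $g$ to block $j$ contains each $\sigma_a$ exactly $p_aw$ times.

Let $N_f$ be the number of Pauli strings $f$ of this weight, and let $a_f$ be their common probability. By the method of types, the probability of a good pair is
$$q=N_f\,a_f\,2^{-o(w)}=2^{-m\,d(0.23\|0.155)-o(w)},$$
where $d(\cdot\|\cdot)$ is the binary relative entropy. Since $23\,d(0.23\|0.155)<0.638$, we have $q\ge2^{-0.64w}$ for large $w$.

Adding $z_j$ swaps $\sigma_0\leftrightarrow\sigma_3$ and $\sigma_1\leftrightarrow\sigma_2$ in block $j$. So every good pair with $v=(b,h)$ satisfies
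$$\pi(e)=a_f\,C\,\pi(h),\qquad C=(p_0/p_1)^{\eta w}.$$
Let $\tilde\phi_v$ be $\phi_v$ restricted to those $e$ for which $(e,v)$ is good. Each nonzero $\tilde\phi_v$ is then an eigenvector of $\tau^{\otimes n}$ with eigenvalue $a_fC\pi(h)$.

Let $\Pi$ project onto the span of all the $\tilde\phi_v$. In each eigenspace, the rank of $\Pi$ is at most the number of these vectors lying there. Hence
$$y:=\operatorname{Tr}\tau^{\otimes n}\Pi\le\sum_{b,h}a_fC\pi(h)=2^ma_fC.$$
Since $\Pi\tilde\phi_v=\tilde\phi_v$ and $\langle\tilde\phi_v,\phi_v\rangle=\|\tilde\phi_v\|^2$, we have $\|\Pi\phi_v\|\ge\|\tilde\phi_v\|$. Thus
$$x:=\operatorname{Tr}\rho_E\Pi\ge\sum_v\|\tilde\phi_v\|^2=q.$$

Now $N_f=2^{mH(0.23)-o(w)}$, and numerically
$$23\,\big(H(0.23)-1\big)>3.27,\qquad\eta\log(507/31)<3.20.$$
It follows that
$$x/y\ge N_f\,2^{-m-o(w)}/C\ge2^{0.07w-o(w)}\to\infty.$$
Measuring $\{\Pi,I-\Pi\}$ gives, for large $w$,
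$$D_E\ge d(x\|y)\ge x\Big(\log\frac xy-\frac1{\ln2}\Big)\ge q\ge2^{-0.64w}.$$
Comparing with (9), we get $D_E>D_B$ for large $w$. So $\Gamma(0.155)>0$, which completes the proof of Theorem 3. ∎

## 7. Consequences

**Corollary 8.** *Let $0<p\le p_c$, for example $0<p\le0.04$.*

1. *For every $\delta>0$, quantum LDPC codes with check weight $O_\delta(1)$ achieve rate $Q(\mathcal D_p)-\delta$.*
2. *The private classical capacity of $\mathcal D_p$ is strictly larger than its quantum capacity.*
3. *The one-way distillable entanglement of the two-qubit Werner state of fidelity $1-p$ is $1-H(p)$.*

*Proof.* (1) Mittal, Srivastava, Tulsiani and Wootters [3] construct such codes within $\delta$ of the hashing bound. By Theorem 3, that bound is the capacity.

(2) Leung and Watrous [14] give a qubit state $\rho_0$ with $I_c(\rho_0,\mathcal D_p)<0$. Let $U$ be uniform on $\{0,1,2,3\}$ and send $\sigma_U\rho_0\sigma_U$. The average input is $I/2$. By Devetak's coding theorem [4] and Pauli covariance, the private capacity is at least
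$$I(U;B)-I(U;E)=I_c(I/2,\mathcal D_p)-I_c(\rho_0,\mathcal D_p)>1-H(p)=Q(\mathcal D_p).$$

(3) The one-way distillable entanglement of a Bell-diagonal state equals the quantum capacity of the corresponding Pauli channel [5]. ∎

The exact value of $p_c$ remains open, as does the capacity for $p_c<p<1/4$. Neither constant in Theorem 3 has been optimized.
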